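\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Bun{\mathrm{Bun}}\def\Div{\mathrm{Div}}\def\Eis{\mathrm{nEis}}\def\CT{\mathrm{nCT}}
\def\D{\mathrm{D}}\def\gr{\mathrm{gr}}\def\RHom{\mathrm{RHom}}\def\IC{\mathrm{IC}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cS{\mathcal{S}}\def\cP{\mathcal{P}}
\def\g{\hat{\mathfrak g}}\def\tt{\hat{\mathfrak t}}\def\uu{\hat{\mathfrak u}}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\X{\mathbb{X}}

\title{Geometric Eisenstein Series, Hecke Equivariance, and the Sharpness of Genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

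\begin{document}

\begin{abstract}
Hamann attached to a toral $L$-parameter an Eisenstein sheaf on the stack of $G$-bundles on the Fargues--Fontaine curve. He conjectured that for generic regular parameters it is a perverse Hecke eigensheaf with explicit stalks. We prove this for every quasi-split $p$-adic group, every $\ell\neq p$ and every coefficient ring, without assuming regularity. We also prove the converse: over a field, perversity and the formula for the stalks are each equivalent to genericity. The Hecke property comes from a theorem about arbitrary parabolics. When $\ell$ is invertible, the Eisenstein functor commutes with Hecke operators under a vanishing condition on only one of the two dual nilradicals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Picture over Function Fields}
Let $P$ be a parabolic subgroup of a reductive group $G$, with Levi factor $M$. Over a smooth projective curve, the correspondence
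\[ \Bun_M\xleftarrow{\ \mathfrak q\ }\Bun_P\xrightarrow{\ \mathfrak p\ }\Bun_G \]
defines an Eisenstein functor $\mathfrak p_!\mathfrak q^*$. In general it commutes neither with Hecke operators nor with Verdier duality. Braverman and Gaitsgory \cite{BG} obtained both properties by compactifying $\mathfrak p$. They later showed, for the Borel, that the difference between the two functors is governed by the deformations of the eigenvalue as a $\hat B$-local system \cite{BG2}; see \cite{FH} for other parabolics. No compactification should therefore be needed when the dual nilradical has no cohomology. On a curve of genus at least two the Euler characteristic rules this out. For a $p$-adic Weil group it is the typical situation.

\subsection{The Picture over the Fargues--Fontaine Curve}
Let $E/\Q_p$ be finite, with residue field $\mathbb F_q$ and Weil group $W$. Let $G/E$ be quasi-split, with Borel pair $T\subset B$. Let $\ell\ne p$, and let $\Lambda$ be any $\Z_\ell[\sqrt q]$-algebra. A parameter $\phi_T:W\to{}^LT(\Lambda)$ determines a character $\chi$ of $T(E)$, a parameter $\phi$ of $G$, and an eigensheaf $\cS_{\phi_T}$ on $\Bun_T$. We write $\Eis_P$ for the normalized Eisenstein functor.

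\begin{definition}
The parameter $\phi_T$ is \emph{generic} if $R\Gamma(W,(\g/\tt)\circ\phi_T)=0$.
\end{definition}

This is the notion used in \cite{Ham}. The main theorem of that paper \cite[Theorem 1.12]{Ham} shows that $\Eis_B(\cS_{\phi_T})$ is perverse and computes its stalks and its Verdier dual. It assumes that the Fargues--Scholze correspondence is compatible with a classical one, and that $\ell$ is very decent. It also restricts $\Lambda$, and requires $\phi_T$ to be integral with generic and regular reduction. The Hecke property is obtained for tilting modules, under additional conditions depending on the highest weight. Hamann conjectured that genericity and regularity suffice for all of this \cite[Conjecture 1.20]{Ham}. Our main theorem shows that genericity alone suffices.

\begin{theorem}[Theorems \ref{thm:stalks}, \ref{thm:clean} and \ref{thm:eigen}]\label{thm:A}
Let $\phi_T:W\to{}^LT(\Lambda)$ be generic, and put $\cF=\Eis_B(\cS_{\phi_T})$.
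\begin{enumerate}
\item $\cF$ is a Hecke eigensheaf with eigenvalue $\phi$. The eigen-isomorphisms exist for all $V\in\mathrm{Rep}_\Lambda({}^LG^I)$ and are compatible with morphisms, fusion and composition.
\item The stalk of $\cF$ at $b\in B(G)$ is
\[ \bigoplus_{\nu\in B(T),\ \nu\mapsto b} i_{B\cap M_\nu}^{M_\nu}(\chi)\otimes\delta_b^{-1/2}[-\langle2\rho,\nu_b\rangle], \]
where $M_\nu\simeq J_b$ is the centralizer of the Newton point of $\nu$.
\item $\cF$ is perverse and ULA, and $\mathbb D\cF\simeq\Eis_B(\cS_{\phi_T^\vee})$.
\item $\cF\simeq\Eis_B(\cS_{w\phi_T})$ for all $w$ in the relative Weyl group.
\end{enumerate}
\end{theorem}

The remaining hypothesis cannot be weakened.

\begin{theorem}[Theorem \ref{thm:converse}]\label{thm:B}
Let $\phi_T$ be any toral parameter. If the summand of $\Eis_B(\cS_{\phi_T})$ indexed by each $\nu\in B(T)$ is supported on the image of $\nu$ in $B(G)$, then $\phi_T$ is generic. If $\Lambda$ is a field, then genericity, the formula in Theorem \ref{thm:A}(2), and perversity of $\Eis_B(\cS_{\phi_T})$ are equivalent.
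\end{theorem}

The Hecke property by itself holds in a larger range. Let $\uu^-$ be the nilradical of the Lie algebra of the parabolic opposite to $\hat P$.

\begin{theorem}[Theorem \ref{thm:linear}]\label{thm:C}
Suppose that $\ell\in\Lambda^\times$, and let $P$ be any parabolic. For $Y\in\D(\Bun_M)$ with $R\Gamma(W,T_{\uu^-}Y)=0$, there are canonical $W^I$-equivariant isomorphisms
\[ \Eis_P(T_{V|{}^LM^I}Y)\simeq T_V\Eis_P(Y), \]
natural in $Y$ and $V$ and compatible with fusion and composition. In particular, if $R\Gamma(W,\uu^-\circ\phi_M)=0$, then $\Eis_P$ takes eigensheaves with eigenvalue $\phi_M$ to eigensheaves.
\end{theorem}

This covers, for example, the parameter of the trivial representation, which is not generic unless $G=T$. We do not prove Theorem \ref{thm:C} when $\ell$ is not invertible, and we do not decide whether its hypothesis is necessary for the Hecke property. As an application of Theorem \ref{thm:A}, we prove the conjectural description of Weil group actions on the cohomology of local shtuka spaces in \cite[Conjecture 1.18]{Ham}.

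Several related results have appeared since \cite{Ham}. For $\mathrm{GL}_n$, Nguyen \cite{Ng} described eigensheaves at suitable parameters, and Zou \cite{Zou2} established the categorical correspondence at parameters of Langlands--Shahidi type, with integral coefficients. For general groups, the cleanness behind Theorem \ref{thm:A}(2)--(3) is predicted in \cite{Han,HL}. Gleason, Hamann, Ivanov, Louren\c co and Zou \cite{GHILZ} deduce unconditional cases of it, with torsion coefficients, from work of Yang and Zhu on the tame categorical correspondence. Castro \cite{Cas} constructs $\overline{\Q}_\ell$-eigensheaves for a wider class of parameters, under hypotheses on the categorical and classical correspondences. Our proofs use no local Langlands correspondence beyond tori, and no spectral action. They do use the foundational results of \cite{FS,HI,HHS,Sch}.

The starting point is the filtration on $T_V\Eis_P(Y)$, constructed for the Borel in \cite{Ham}. To split it for all $V$ at once, we treat the adjoint representation first. The element of $\g$ defining the filtration lifts uniquely to a map $\Eis_P(Y)\to T_{\g}\Eis_P(Y)$. This lift acts on every $T_V\Eis_P(Y)$, and its eigenspaces give the splitting. For generic toral parameters, we remove the denominators by working in the universal family. The stalks are found by translating a classical intertwining operator with minuscule Hecke operators, in the spirit of Jantzen's translation functors. The costalks are found by a lattice point argument.

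In \S\ref{s:not} we fix notation, and in \S\ref{s:filt} we construct the filtration. Theorem \ref{thm:C} is proved in \S\ref{s:lin}, Theorem \ref{thm:A} in \S\S\ref{s:stalks}--\ref{s:eigen}, and Theorem \ref{thm:B} in \S\ref{s:conv}. Applications are given in \S\ref{s:app}. The appendix treats intertwining operators.

\section{Notation}\label{s:not}

\begin{itemize}
\item $\Gamma$ is the Galois group of $E$, and $\deg:W\to\Z$ is the degree. We write $E'$ for the splitting field of $G$ and put ${}^LG=\hat G\rtimes\mathrm{Gal}(E'/E)$.
\item All Borel, parabolic and Levi subgroups are defined over $E$ and contain $T$. The relative Weyl group is $W_G$, and $2\rho$ is the sum of the positive roots. \emph{Rank} means relative semisimple rank. Parabolic induction $i_P^G$ is normalized.
\item $\D(-)$ is the six functor formalism with $\Lambda$-coefficients used in \cite{HHS}, obtained from \cite{Sch}. On $\Bun_G$ it agrees with $\D_{\mathrm{lis}}$ of \cite{FS}. Eisenstein functors, Hecke operators and stalks commute with extension of scalars.
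\item We view $W^I$-equivariant sheaves as sheaves over $\Div^I=(\Div^1)^I$. Then $R\Gamma(W,-)$ is pushforward along the proper map $\Div^1\to\ast$.
\item Hecke operators and class field theory are normalized as in \cite{Ham}. In particular the cyclotomic character corresponds to $|\cdot|$. We omit the restriction from ${}^LG$ to ${}^LM$ from the notation.
\item A \emph{Hecke eigensheaf} is a sheaf $X$ with $W^I$-equivariant isomorphisms $T_VX\simeq X\boxtimes(V\circ\phi)$. These must be natural in $V$, and compatible with fusion (maps of index sets) and with composition $T_VT_{V'}\simeq T_{V\boxtimes V'}$ \cite[Definition 3.1]{Ham}.
\item For $b\in B(G)$, the functors $j_{b\sharp}\dashv j_b^*\dashv j_{b*}$ and $j_{b!}\dashv j_b^!$ relate $\D(J_b(E),\Lambda)$ and $\D(\Bun_G)$. From now on they are \emph{renormalized}. The three pushforwards include the twist $\delta_b^{-1/2}[-\langle2\rho,\nu_b\rangle]$, where $\delta_b$ is the modulus character of \cite{HI}, and the two pullbacks include its inverse. Thus $X$ is perverse if $j_b^*X\in\D^{\le0}$ and $j_b^!X\in\D^{\ge0}$ for all $b$.
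\item The three pushforwards are fully faithful. The natural map $j_{b\sharp}\sigma\to j_{b!}\sigma$ is an isomorphism exactly when $j_{b\sharp}\sigma$ is supported on $b$.
\item $X$ is ULA if and only if $(j_b^*X)^K$ is perfect for all $b$ and all open pro-$p$ subgroups $K$.
\end{itemize}

\subsection{Eisenstein Functors}
Let $P=MU$, and let $\xi$ be the character $\det\mathrm{Lie}\,U$ of $M$. Put
\[ \IC_P=\mathfrak q^*\delta_P^{1/2}[\dim\Bun_P],\qquad \Eis_P=\mathfrak p_!(\mathfrak q^*(-)\otimes\IC_P), \]
and let $\CT_P$ be the right adjoint of $\Eis_P$. We use the following known facts.

\begin{proposition}\label{prop:known}
\leavevmode
\begin{enumerate}
\item Eisenstein functors are transitive \cite[\S4.3]{HI}.
\item Let $b\in B(M)$ be basic. If $\nu_b$ is negative on all roots of $U$, then $\Eis_Pj_{b!}\simeq j_{b!}$. If it is positive on all of them, then $\Eis_Pj_{b!}\simeq j_{b\sharp}$. If it vanishes on all of them, then $\Eis_Pj_{b!}$ is $j_{b!}$ composed with parabolic induction. See \cite[\S2.2]{HHS} and \cite[\S2]{Tak}.
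\item $\Eis_P$ preserves ULA sheaves supported on finitely many components \cite[Theorem 1.2.1]{HHS}.
\end{enumerate}
\end{proposition}

For $\nu\in B(T)=\X_*(T)_\Gamma$, let $\cS^\nu$ be the character $\chi$ placed on $\Bun_T^\nu$, so that $\cS_{\phi_T}=\bigoplus_\nu\cS^\nu$. This is an eigensheaf \cite{Zou1}, and
\begin{equation}\label{eq:torus}
T_V\cS^\nu\simeq\bigoplus_{\lambda\in\X_*(T)_\Gamma}\cS^{\nu-\lambda}\boxtimes(V(\lambda)\circ\phi_T),
\end{equation}
where $V(\lambda)$ is the weight space for $\hat T^\Gamma$. Put $\cE_B^\nu=\cE_B^\nu(\chi)=\Eis_B(\cS^\nu)$, and let $b(\nu)\in B(G)$ be the image of $\nu$. The nonempty fibres of $\nu\mapsto b(\nu)$ are the $W_G$-orbits, and $\cE_B^\nu$ is supported on $\{b\preceq b(\nu)\}$ \cite[Corollary 2.12, Lemma 8.3]{Ham}.

Let $M_\nu$ be the centralizer of the Newton point of $\nu$. The group $\X_*(T/Z(M_\nu))_\Gamma$ is torsion-free, so $\nu$ has trivial image in it. This identifies $J_{b(\nu)}$ with $M_\nu$, compatibly with $T$ and the Borel subgroups containing it. Put $\rho_\nu=i_{B\cap M_\nu}^{M_\nu}(\chi)$. Proposition \ref{prop:known} gives
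\begin{equation}\label{eq:chambers}
\cE_B^\nu\simeq j_{b(\nu)!}\rho_\nu\ \text{ for $\nu$ antidominant},\qquad
\cE_B^\nu\simeq j_{b(\nu)\sharp}\rho_\nu\ \text{ for $\nu$ dominant}.
\end{equation}

\subsection{Generic Parameters in Families}\label{ss:generic}
The complex $R\Gamma(W,(\g/\tt)\circ\phi_T)$ is perfect and commutes with base change \cite[\S VIII.2]{FS}. So genericity is an open condition, which can be checked at geometric points.

For a coroot $\alpha$ with field of definition $E_\alpha$, let $n_\alpha:E_\alpha^\times\to T(E)$ be its norm. Let $\varepsilon_\alpha$ be the character, of order at most two, by which $W_{E_\alpha}$ acts on $\g_\alpha$. Put $\chi_\alpha=\varepsilon_\alpha\cdot(\chi\circ n_\alpha)$. Over a field, the $\Gamma$-orbit of $\g_\alpha$ has nonzero cohomology exactly when $\chi_\alpha\in\{1,|\cdot|\}$. Hence genericity means that $\chi_\alpha\notin\{1,|\cdot|^{\pm1}\}$ for all $\alpha$ \cite[\S3.2]{Ham}. It is preserved by $W_G$ and by $\phi_T\mapsto\phi_T^\vee$.

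\begin{lemma}\label{lem:univ}
Every generic parameter is obtained by extension of scalars from a generic parameter over a finitely generated $\Z_\ell[\sqrt q]$-algebra $A$ with the following properties.
\begin{enumerate}
\item $A$ is Cohen--Macaulay and $\ell$-torsion-free, and $A[1/\ell]$ is smooth over $\Q_\ell$.
\item The generic points of $\mathrm{Spec}(A/\ell)$ map to generic points of the special fibre of $Z^1(W,\hat T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $Z^1(W,\hat T)$ is a disjoint union of affine flat local complete intersections over $\Z_\ell$ \cite[Theorem VIII.1.3]{FS}. It is a group scheme, so its generic fibre is smooth. The given parameter factors through an open and closed affine $\mathrm{Spec}\,R$ in its base change to $\Z_\ell[\sqrt q]$. Write the generic locus there as $\bigcup_{i=1}^mD(f_i)$. The $f_i$ generate the unit ideal of $\Lambda$, so $R\to\Lambda$ factors through the smooth $R$-algebra $A=R[y_1,\dots,y_m]/(\sum f_iy_i-1)$.
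\end{proof}

Each irreducible component of the special fibre is stable under unramified twists by the maximal subtorus of $\hat T^\Gamma$, because that torus is connected.

\section{The Filtration on Hecke Operators}\label{s:filt}

View $\xi$ as a $\Gamma$-invariant central cocharacter of $\hat M$. Acting diagonally, it grades each representation of ${}^LG^I$ as $V=\bigoplus_nV_n$, where the $V_n$ are representations of ${}^LM^I$. In particular $\uu^-=\bigoplus_{n<0}\g_n$.

All filtrations are finite and increasing. An $r$-filtered object is a $\Z^r$-indexed diagram which is a finite filtration in each variable. The next statement extends \cite[Theorem 6.1]{Ham}, and its proof follows the same method.

\begin{proposition}\label{prop:filt}
Let $Y\in\D(\Bun_M\times\Div^J)$, let $V^1,\dots,V^r$ be representations of powers of ${}^LG$, and put $V^{[j]}=V^j\boxtimes\dots\boxtimes V^1$. Then $T_{V^r}\cdots T_{V^1}\Eis_P(Y)$ underlies an $r$-filtered object $\Phi(V^r,\dots,V^1;Y)$, which is functorial in all its arguments and compatible with fusion. It has the following properties.
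\begin{enumerate}
\item Forgetting the last filtration gives $T_{V^r}\Phi(V^{r-1},\dots,V^1;Y)$. For $j<r$, forgetting the $j$th filtration replaces the pair $V^{j+1},V^j$ by $V^{j+1}\boxtimes V^j$.
\item The $n$th graded piece of the $j$th filtration is $\Phi(V^r,\dots,V^{j+1};T_{V^{[j]}_n}Y)$, with its filtrations shifted by $n$. For $i<j$, the $i$th filtration on this piece is induced by the grading of $V^{[i]}$.
\end{enumerate}
In particular $\gr_n\Phi(V;Y)=\Eis_P(T_{V_n}Y)$. The same holds with $W$ replaced by the Weil group of a finite extension of $E$.
\end{proposition}

\begin{proof}
Let $Z$ classify a $P$-bundle $\mathcal G$, a tuple of legs, and a chain of modifications
\[ \mathcal G\times^PG=\mathcal V_0\dashrightarrow\mathcal V_1\dashrightarrow\dots\dashrightarrow\mathcal V_r. \]
The $j$th modification takes place at the legs of $V^j$ and is bounded by the support of its Satake sheaf. By base change and the projection formula, the object to be filtered is $f_!(\mathfrak q^*Y\otimes\IC_P\otimes\mathcal K)$. Here $f$ remembers $\mathcal V_r$ and the legs, and $\mathcal K$ is the twisted product of the Satake sheaves.

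Since $G/P$ is proper, at each geometric point $\mathcal G$ induces a $P$-reduction $\mathcal G_j$ of $\mathcal V_j$. Put $n_j=\langle\xi,\kappa(\mathcal G)-\kappa(\mathcal G_j)\rangle$, where $\kappa$ is the Kottwitz invariant of the associated $M$-bundle. By the closure relations for semi-infinite orbits \cite[Proposition VI.3.1]{FS}, the locus $n_j\le n$ is open, and $\mathcal G_j$ exists in families on the locus $n_j=n$. We define $\Phi$ by extension by zero from the opens $\{n_1\le a_1,\dots,n_r\le a_r\}$. Functoriality, fusion and (1) follow from base change.

For (2), base change along $\mathcal G_j$ reduces us to $j=r$. Push forward from the locus $n_r=n$ to the stack of modifications $\mathcal G\dashrightarrow\mathcal G_r$. Then push forward to the stack which remembers only $\mathcal G_r$ and the induced modification of $M$-bundles. After trivializing $\mathcal G_r$ along the legs, the second map is $\mathrm{Gr}_P\to\mathrm{Gr}_M$. So $\mathcal K$ is carried to the constant term of the Satake sheaf of $V^{[r]}$. By \cite[\S\S VI.7, VI.9, VI.11]{FS} and \cite{Sch}, this is the Satake sheaf of $V^{[r]}_n$, tensored with $\Lambda[-n](-n/2)$. The pullbacks of $\IC_P$ along $\mathcal G$ and along $\mathcal G_r$ differ by $\Lambda[n](n/2)$, by \eqref{eq:torus} for $\mathbb G_m$. These factors cancel, and we obtain $\Eis_P(T_{V^{[r]}_n}Y)$.

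Finally, the functions $n_i$ with $i<r$ filter this constant term. The graded pieces are convolutions of constant terms, so they lie in the Satake category. Where the legs are distinct, these filtrations are given by the gradings of the $V^{[i]}$. Restriction to that locus is fully faithful on the Satake category \cite[Proposition VI.9.3]{FS}, so the same is true everywhere.
\end{proof}

\section{Hecke Equivariance of Eisenstein Functors}\label{s:lin}

Call $Y\in\D(\Bun_M\times\Div^J)$ \emph{$P$-generic} if $R\Gamma(W,T_{\uu^-}Y)=0$. The functor $R\Gamma(W,-)$ commutes with $\Eis_P$ and with Hecke operators at other legs. In particular, Hecke operators preserve $P$-generic sheaves. Throughout this section $Y$ is $P$-generic.

\subsection{Lifting the Grading Element}\label{ss:lift}
The element $H=d\xi(1)\in\g_0$ is fixed by ${}^LM$, so it defines a map $H:Y\to T_{\g_0}Y$. Here and below, the source is pulled back along the new leg. We write $H_V$ for the endomorphism of $V$ which is multiplication by $n$ on $V_n$.

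Let $N_a$ be the $a$th step of the first filtration on $\Phi(V^r,\dots,V^1,\g;Y)$. It is an $r$-filtered object. By Proposition \ref{prop:filt}(2), we have $R\Gamma(W,N_{-1})=0$ along the leg of $\g$. By adjunction, the map
\[ H:\Phi(V^r,\dots,V^1;Y)\longrightarrow\Phi(V^r,\dots,V^1;T_{\g_0}Y)=N_0/N_{-1} \]
\emph{lifts uniquely to $N_0$}. Forgetting one of the remaining filtrations, or passing to its graded pieces, preserves the vanishing of $R\Gamma(W,N_{-1})$. These operations therefore carry the lift to the corresponding unique lift.

For $r=0$ we obtain a map, natural in $Y$,
\[ h_Y:\Eis_P(Y)\to T_{\g}\Eis_P(Y). \]
The case $r=1$ shows that $T_V(h_Y)$ underlies a filtered map $\Phi(V;Y)\to\Phi(V\boxtimes\g;Y)$ whose associated graded is induced by $H$.

\begin{lemma}\label{lem:sym}
The map $T_{\g}(h_Y)\circ h_Y:\Eis_P(Y)\to T_{\g\boxtimes\g}\Eis_P(Y)$ is invariant under exchange of the two legs.
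\end{lemma}

\begin{proof}
It lifts $H\boxtimes H$ to step $0$ of $\Phi(\g\boxtimes\g;Y)$. The pieces of step $-1$ come from $\g_a\boxtimes\g_b$ with $a+b<0$. One of $a,b$ is negative, so $R\Gamma(W^2,-)$ kills them. Hence the lift is unique, and it is symmetric because $H\boxtimes H$ is.
\end{proof}

Let $V$ be a representation of ${}^LG^I$, and let $i\in I$. Restrict $T_V(h_Y)$ to the locus where the leg of $\g$ equals the $i$th leg, and compose with the action $V\otimes\g\to V$ of the $i$th factor. Summing over $i$ gives a filtered endomorphism $h_{V,Y}$ of $\Phi(V;Y)$, which acts on $\gr_n$ by $n$. It is natural in $V$ and $Y$, and it is compatible with fusion by the Leibniz rule. By construction,
\begin{equation}\label{eq:leibniz}
h_{V\boxtimes V',Y}=T_V(h_{V',Y})+T_{V'}(h_{V,Y}).
\end{equation}

\begin{lemma}\label{lem:split}
Let $X$ be a filtered object of an idempotent complete $\Lambda$-linear stable category. Let $h$ be a filtered endomorphism acting on $\gr_nX$ by $n$. Suppose that $n-m\in\Lambda^\times$ whenever $n\ne m$ and $\gr_nX,\gr_mX\ne0$. Then there is a unique filtered isomorphism $\eta:\gr X\to X$ which induces the identity on graded pieces and satisfies $h\eta=\eta\,\gr(h)$ after forgetting filtrations.
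\end{lemma}

\begin{proof}
Induction on the length of the filtration gives $\prod_n(h-n)=0$. The Chinese remainder theorem then gives idempotents $e_n$ of the filtered object $X$. The image of $e_n$ has a single graded piece, so it is $\gr_nX$. This defines $\eta$.

Two such maps differ by a filtered automorphism of $\gr X$, that is, a triangular matrix, with identity diagonal. It commutes with $\gr(h)$, so it is the identity.
\end{proof}

\subsection{The Equivariance Theorem}

\begin{theorem}\label{thm:linear}
Suppose that $\ell\in\Lambda^\times$. For $P$-generic $Y$, let
\[ \eta_{V,Y}:\Eis_P(T_VY)\xrightarrow{\ \sim\ }T_V\Eis_P(Y) \]
be the isomorphism attached to $h_{V,Y}$ by Lemma \ref{lem:split}. It is natural in $V$ and $Y$, it is compatible with fusion, and
\[ \eta_{V\boxtimes V',Y}=T_V(\eta_{V',Y})\circ\eta_{V,T_{V'}Y}. \]
\end{theorem}

\begin{proof}
Lemma \ref{lem:split} applies because $\Lambda$ is a $\Q$-algebra. A filtered map commuting with the operators $h$ becomes diagonal under the isomorphisms $\eta$, so it becomes its associated graded. This gives naturality and fusion. We prove the last formula in three steps. Put $\eta'=\eta_{V',Y}$ and $Y'=T_{V'}Y$.

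\emph{Step 1.} We claim that $T_V(\eta')$ underlies a filtered isomorphism
\[ \bigoplus_b\Phi(V;T_{V'_b}Y)\to\Phi(V\boxtimes V';Y) \]
inducing the identity on graded pieces, where the filtration of the $b$th summand is shifted by $b$.

The lift of \S\ref{ss:lift} for $r=2$ defines an endomorphism of the bifiltered object $\Phi(V,V';Y)$. By uniqueness of lifts it has three properties. It acts by $b$ on the $b$th graded piece of the first filtration. It becomes $T_V(h_{V',Y})$ when the second filtration is forgotten. It becomes $H_{V'}$ on the graded pieces of the second filtration. The first property lets us apply Lemma \ref{lem:split} to the first filtration, in the category of filtered objects. By the second, the resulting splitting lifts $T_V(\eta')$. By the third, it induces the identity on graded pieces.

\emph{Step 2.} We claim that
\begin{equation}\label{eq:step2}
T_{\g}(\eta')\circ h_{Y'}=T_{V'}(h_Y)\circ\eta'.
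\end{equation}
Put $u=T_{\g}(\eta')^{-1}\circ T_{V'}(h_Y)\circ\eta'$. By Step 1, $u$ is filtered, with associated graded $H$. Lemma \ref{lem:sym} gives
\[ T_{V'}(h_Y)\circ h_{V',Y}=T_{\g}(h_{V',Y})\circ T_{V'}(h_Y). \]
So $u$ commutes with $H_{V'}$ and is diagonal with respect to $Y'=\bigoplus_bT_{V'_b}Y$. Its $b$th diagonal entry lifts $H$ to step $0$ of $\Phi(\g;T_{V'_b}Y)$. By uniqueness, $u=h_{Y'}$.

\emph{Step 3.} By \eqref{eq:step2}, $T_V(\eta')$ intertwines $h_{V,Y'}$ with $T_{V'}(h_{V,Y})$. It also intertwines $H_{V'}$ with $T_V(h_{V',Y})$. The map $\eta_{V,Y'}$ commutes with $H_{V'}$ by naturality. Hence, by \eqref{eq:leibniz}, the composite $T_V(\eta')\circ\eta_{V,Y'}$ intertwines $H_V+H_{V'}$ with $h_{V\boxtimes V',Y}$. By Step 1 it is filtered and induces the identity on graded pieces. Lemma \ref{lem:split} identifies it with $\eta_{V\boxtimes V',Y}$.
\end{proof}

If $Y$ is an eigensheaf with eigenvalue $\phi_M$, then $R\Gamma(W,T_{\uu^-}Y)=Y\otimes R\Gamma(W,\uu^-\circ\phi_M)$. This completes the proof of Theorem \ref{thm:C}.

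\section{Stalks, Costalks, and Verdier Duality}\label{s:stalks}

In this section $\Lambda$ is arbitrary and $\phi_T$ is generic.

\subsection{The Functional Equation}

\begin{proposition}\label{prop:rankone}
If $G$ has rank one, then $\cE_B^\nu\simeq\cE_{B^-}^\nu$ for all $\nu$.
\end{proposition}

\begin{proof}
If $b(\nu)$ is basic, this is Proposition \ref{prop:inter}. Otherwise the two sheaves are $j_{b(\nu)\sharp}\chi$ and $j_{b(\nu)!}\chi$ by \eqref{eq:chambers}, and we must show that the first is supported on $b(\nu)$. Since it is ULA, we may assume that $\Lambda=k$ is an algebraically closed field.

\emph{Reduction to a group whose centre is an induced torus.} Embed $Z(G)$ in an induced torus $Z'$, and put $G'=(G\times Z')/Z(G)$, with Borel pair $T'\subset B'$. Since $k^\times$ is divisible, $\chi$ extends to a smooth character of $T'(E)$, which is again generic. We have $\Bun_B=\Bun_G\times_{\Bun_{G'}}\Bun_{B'}$. So $\cE_B^\nu$ is a summand of the pullback of the corresponding sheaf for $G'$, and likewise for $B^-$. An element $b\preceq b(\nu)$ with the same image in $B(G')$ as $b(\nu)$ equals $b(\nu)$. We may thus replace $G$ by $G'$.

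\emph{A minuscule representation.} The group $G_{\mathrm{ad}}$ is a Weil restriction of $\mathrm{PGL}_2$ or of $\mathrm{PU}_3$. Let $L$ be the field of definition of a fundamental coweight. Since $H^1(L,\X_*(Z'))=0$, this coweight lifts to $\mu\in\X_*(T)$ defined over $L$. Let $V$ be the minuscule representation of $\hat G\rtimes W_L$ of highest weight $\mu$. Its weights under $\xi=2\rho$ are $\pm1$ in the first case and $0,\pm2$ in the second. The image of $\mu$ generates $\X_*(T_{\mathrm{ad}})_\Gamma\simeq\Z$, and $b(\nu)$ is basic exactly when $\nu$ maps to $0$ there.

\emph{A deformation.} Put $R=k[[x]]$, and deform $\phi_T$ to
\begin{equation}\label{eq:deform}
\phi_R(\gamma)=(2\rho)(1+x)^{\deg\gamma}\cdot\phi_T(\gamma).
\end{equation}
This parameter is generic. Its character satisfies $\chi_R\ne\chi_R^s$, where $W_G=\{1,s\}$. It suffices to prove the proposition over $R$.

\emph{Splitting.} We claim that the filtrations on $T_V\cE_B^\nu$ and $T_V\cE_{B^-}^\nu$ split after forgetting the Weil action, and likewise for $V^\vee$. If $\mathrm{char}\,k\ne2$, apply Lemma \ref{lem:split} to $h_{V,\cS^\nu}$.

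Suppose that $\mathrm{char}\,k=2$. The group $W_L$ acts on the graded pieces through characters. Modulo $x$, their ratios are restrictions of the $\chi_\alpha$ to subgroups of index at most two. These restrictions are nontrivial, because $\chi_\alpha\ne1$ and $k^\times$ has no element of order two. So some element of $k[W_L]$ acts on the graded pieces by scalars that are distinct modulo $x$. Its eigenspaces split the filtration.

\emph{Translation.} Suppose that $\cE_B^\nu\simeq\cE_{B^-}^\nu$. Applying $T_V$ gives
\[ \bigoplus_\lambda\cE_B^{\nu-\lambda}\simeq\bigoplus_\lambda\cE_{B^-}^{\nu-\lambda}, \]
where $\lambda$ runs over the weights of $V$. Put $\nu'=\nu-\mu$, and suppose that $b(\nu')$ is not basic. By \eqref{eq:chambers}, the ring $\mathrm{End}(\cE_B^{\nu'})=R$ is local. So $\cE_B^{\nu'}$ is a summand of a single term $\cE_{B^-}^{\nu''}$ on the right.

By support, $b(\nu'')$ is not basic. Thus this term is indecomposable and $\cE_B^{\nu'}\simeq\cE_{B^-}^{\nu''}$. Comparing the maximal points of the supports gives $\nu''\in\{\nu',s\nu'\}$. If $\nu''=s\nu'$, the stalks at that point would give $\chi_R=\chi_R^s$. Hence $\nu''=\nu'$.

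The statement for $\nu$ therefore implies the statement for $\nu-\mu$, and, using $V^\vee$, for $\nu+\mu$. Starting from the basic case, we reach every $\nu$.
\end{proof}

\begin{theorem}\label{thm:stalks}
Up to isomorphism, $\cE^\nu=\cE_B^\nu$ does not depend on the Borel $B\supset T$, and
\[ \cE^\nu\simeq j_{b(\nu)\sharp}\rho_\nu\simeq j_{b(\nu)!}\rho_\nu. \]
\end{theorem}

\begin{proof}
Two adjacent Borels lie in a common parabolic whose Levi factor has rank one. Proposition \ref{prop:rankone} and transitivity show that they give isomorphic sheaves, and any two Borels are joined by a gallery. Now choose Borels which meet $M_\nu$ in $B\cap M_\nu$ and make $\nu$ dominant, respectively antidominant, and use \eqref{eq:chambers}.
\end{proof}

Summing over $\nu$ gives Theorem \ref{thm:A}(2). Conjugating $\phi_T$ by $w$ amounts to conjugating $B$ by $w^{-1}$, so we also get Theorem \ref{thm:A}(4).

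\subsection{Constant Terms}
To compute costalks, we must show that only principal series can occur in them. The following lemma lets us spread this property from one chamber to all of them.

\begin{lemma}\label{lem:lattice}
Let $L_0\subset L$ be full lattices in a nonzero Euclidean space. Let $S\subset L$ be nonempty and disjoint from balls of arbitrarily large radius. Then there are $y_0\in S$ and $0\ne\mu\in L_0$ such that the closed ball with centre $y_0-\mu$ and radius $|\mu|$ meets $S$ only in $y_0$.
\end{lemma}

\begin{proof}
Let $\delta$ be the length of a shortest nonzero vector of $L$. By Minkowski's theorem, applied to long thin cylinders, there is an $r$ such that every line through $0$ passes within $\delta/8$ of a nonzero vector of $L_0$ of length at most $r$.

Choose a point $a$ at distance at least $2r$ from $S$, and translate so that $0$ is a nearest point of $S$. Then $2(y,a)\le|y|^2$ for all $y\in S$. Choose a nonzero $m=ta+e\in L_0$ with $0\le t\le1/2$ and $|e|\le\delta/8$. If $y\in S$ and $|y-m|\le|m|$, then
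\[ |y|^2\le2(y,m)\le\tfrac12|y|^2+\tfrac\delta4|y|. \]
So $|y|\le\delta/2$ and $y=0$. Take $y_0=0$ and $\mu=-m$.
\end{proof}

For a Levi $M$, let $\cP_M\subset\D(\Bun_M)$ be the stable subcategory generated under colimits by the sheaves $\cE^\nu(\chi^w)$ for the group $M$, where $\nu\in B(T)$ and $w\in W_G$. These categories are preserved by Eisenstein functors, by transitivity. They are preserved by Hecke operators, with the Weil action forgotten, by Proposition \ref{prop:filt}. Since each generator is supported on one stratum, excision gives
\begin{equation}\label{eq:local}
X\in\cP_M\iff j_{b!}j_b^*X\in\cP_M\text{ for all }b\in B(M).
\end{equation}

\begin{proposition}\label{prop:CT}
We have $\CT_P(\cP_G)\subset\cP_M$ for every parabolic $P=MU$.
\end{proposition}

\begin{proof}
We may assume that $M\ne G$, and we induct on the rank of $M$. Fix a Euclidean metric on $\X_*(T)_{\mathbb R}$ which is invariant under $\Gamma$ and the absolute Weyl group. Let $L_0$ be the cocharacter lattice of the maximal split central torus of $M$. Let $L\subset L_{0,\mathbb R}$ be the orthogonal projection of $\X_*(T)$. Each component of $\Bun_M$ lies over a point of $L$. Let $S\subset L$ be the set of points over which some component of some $\CT_P(X)$, with $X\in\cP_G$, fails to lie in $\cP_M$. We must show that $S$ is empty.

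\emph{$S$ misses an open cone.} Let $X\in\cP_G$. First let $b\in B(M)$ be non-basic, with basic reduction $b_1$ to the centralizer $M_1\subsetneq M$ of its Newton point. Let $Q\subset M$ be the parabolic with Levi $M_1$ for which this Newton point is dominant. By Proposition \ref{prop:known}(2) and adjunction,
\[ j_{b!}j_b^*\CT_P(X)\simeq\Eis_{Q^-}\bigl(j_{b_1!}j_{b_1}^*\CT_Q\CT_P(X)\bigr). \]
This lies in $\cP_M$ by transitivity, induction and \eqref{eq:local}.

Next let $b\in B(M)$ be basic, with $\nu_b$ positive on the roots of $U$. Then $j_b^*\CT_P(X)\simeq j_b^*X$. We check on a generator $X=\cE^\nu(\chi^w)$ that its extension by zero to $\Bun_M$ lies in $\cP_M$. The stalk vanishes unless $b(\nu)=b$ in $B(G)$. In that case, conjugate the pair $(\nu,\chi^w)$ by $W_G$ so that $\nu$ has Newton point $\nu_b$. Then $\nu$ maps to $b$ in $B(M)$, and by Theorem \ref{thm:stalks} we obtain a generator of $\cP_M$.

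By \eqref{eq:local}, $S$ misses the nonempty open cone on which all roots of $U$ are positive.

\emph{$S$ is empty.} Otherwise, take $y_0$ and $\mu$ from Lemma \ref{lem:lattice}. Choose $X\in\cP_G$ and a component $a\in\pi_1(M)_\Gamma$ over $y_0$ with $\CT_P(X)^a\notin\cP_M$. Let $V$ be the Weyl module of $\hat G$ with extremal weight $\mu$. Decompose $V|_{\hat M}=\bigoplus_{y\in L}V[y]$ according to the projection of the weights. All weights have length at most $|\mu|$. Hence only $y$ with $|y|\le|\mu|$ occur, and $V[\mu]$ is the character $\mu$ of $\hat M$.

Pass to right adjoints in Proposition \ref{prop:filt} for $V^\vee$. We find that $\CT_P(T_VX)^{a-\mu}$ is a finite extension of the sheaves $(T_{V[y]}\CT_PX)^{a-\mu}$. The term indexed by $y$ involves only the components of $\CT_PX$ over $y_0-\mu+y$. So it lies in $\cP_M$ if $y\ne\mu$. The total object lies in $\cP_M$ too, since $T_VX\in\cP_G$ and $y_0-\mu\notin S$. Therefore the remaining term $T_\mu(\CT_P(X)^a)$ lies in $\cP_M$. Applying $T_{-\mu}$ gives a contradiction.
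\end{proof}

\begin{theorem}\label{thm:clean}
We have $\cE^\nu\simeq j_{b(\nu)*}\rho_\nu$ for all $\nu$. The sheaf $\Eis_B(\cS_{\phi_T})$ is perverse and ULA, with Verdier dual $\Eis_B(\cS_{\phi_T^\vee})$.
\end{theorem}

\begin{proof}
Let $b\ne b(\nu)$, and put $Z=j_{b!}j_b^!\cE^\nu$. Let $M$ be the centralizer of $\nu_b$, let $b_M$ be the basic reduction of $b$ to $M$, and let $P$ be the parabolic for which $\nu_b$ is antidominant. By Proposition \ref{prop:known}(2),
\[ Z\simeq\Eis_P(j_{b_M!}j_{b_M}^*\CT_P\cE^\nu). \]
So $Z\in\cP_G$ by Proposition \ref{prop:CT}.

Let $X=j_{b'\sharp}\rho'=j_{b'!}\rho'$ be a generator of $\cP_G$. If $b'\ne b$, then $\RHom(X,Z)=\RHom(\rho',j_{b'}^*Z)=0$. If $b'=b$, then
\[ \RHom(X,Z)=\RHom(j_{b!}\rho',\cE^\nu)=\RHom(j_{b\sharp}\rho',\cE^\nu)=\RHom(\rho',j_b^*\cE^\nu)=0. \]
Hence $Z=0$. Thus all costalks of $\cE^\nu$ away from $b(\nu)$ vanish, which is the first claim.

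The sum $\bigoplus_\nu\cE^\nu$ is finite on each quasi-compact open. Its renormalized stalks and costalks are finite sums of the $\rho_\nu$, so it is perverse and ULA. Finally, Verdier duality exchanges the renormalized functors $j_{b!}$ and $j_{b*}$ \cite{HI}, and the contragredient of $\rho_\nu$ is induced from $\chi^{-1}$. Apply the first claim to $\phi_T^\vee$.
\end{proof}

\section{The Eigensheaf over an Arbitrary Coefficient Ring}\label{s:eigen}

\begin{theorem}\label{thm:eigen}
For any $\Lambda$ and any generic $\phi_T$, the sheaf $\cF=\Eis_B(\cS_{\phi_T})$ is a Hecke eigensheaf with eigenvalue $\phi$.
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the category of sheaves $X=\bigoplus_bj_{b!}\sigma_b$ such that $j_{b!}\sigma_b\simeq j_{b*}\sigma_b$ and each $\sigma_b$ is a smooth representation whose invariants under open pro-$p$ subgroups are finite projective. For two such sheaves,
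\[ \RHom(X,X')=\prod_b\RHom_{J_b(E)}(\sigma_b,\sigma'_b). \]
So $\mathcal A$ is closed under extensions and has no negative Ext groups. In particular, a $W^I$-equivariant morphism between such sheaves is just a family of $J_b(E)\times W^I$-equivariant maps $\sigma_b\to\sigma_b'$. By \S\ref{s:stalks} we have $\cF\in\mathcal A$. By Proposition \ref{prop:filt} we have $T_V\cF\in\mathcal A$, and its stalks are filtered by subrepresentations with graded pieces $j_b^*\cF\otimes V_n$.

\emph{The universal case.} Let $\Lambda=A$ be as in Lemma \ref{lem:univ}. Over $A[1/\ell]$, Theorem \ref{thm:linear} gives compatible equivariant splittings
\[ \eta_V:\cF\boxtimes(V\circ\phi)\to T_V\cF \]
of the filtration. We claim that they are defined over $A$. This can be checked on the $K$-invariants of each stalk, which are finite projective $A$-modules. Since $A$ is Cohen--Macaulay, it suffices to check it over $A_{\mathfrak p}$ for each minimal prime $\mathfrak p$ over $\ell$.

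Choose $\gamma\in W_{E'}$ with $\deg\gamma\ne0$, and let it act diagonally on the legs. Its eigenvalues on $\gr_n$ are elements $\lambda(\phi_T(\gamma))$ with $\lambda\in\X_*(T)$ and $\langle2\rho,\lambda\rangle=n$. Twisting $\phi_T$ by $(2\rho)(z)^{\deg}$ multiplies them by $z^{n\deg\gamma}$. So two eigenvalues belonging to different $n$ cannot agree on a whole component of the special fibre of $Z^1(W,\hat T)$. Their difference is therefore a unit in $A_{\mathfrak p}$.

It follows that the filtration has exactly one $\gamma$-equivariant splitting over $A_{\mathfrak p}$, and exactly one over $A_{\mathfrak p}[1/\ell]$. The latter is $\eta_V$, which proves the claim. Being a splitting, $\eta_V$ is an isomorphism over $A$. Equivariance and the required compatibilities are equalities between maps of $\ell$-torsion-free modules, so they hold over $A$.

\emph{The general case.} Extending scalars along $A\to\Lambda$ gives compatible maps $\eta_V$ for all $V$ defined over $A$. Passing to a filtered union gives $\eta_{\mathcal O}$ for the regular representation $\mathcal O=\mathcal O({}^LG^I)$. Any $V\in\mathrm{Rep}_\Lambda({}^LG^I)$ has a functorial $\Lambda$-split resolution
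\[ 0\to V\to\underline V\otimes\mathcal O\to\underline V\otimes\underline{\mathcal O}\otimes\mathcal O\to\cdots, \]
where an underline denotes the trivial action. The map between the two displayed terms involving $\mathcal O$ is the difference of a map of multiplicity spaces and a map induced by the comultiplication. Both commute with $\eta_{\mathcal O}$.

The functors $V\mapsto j_b^*T_V\cF$ are exact, so $\eta_{\mathcal O}$ restricts to a splitting $\eta_V$, natural in $V$. The other compatibilities can be checked after the injection $V\to\underline V\otimes\mathcal O$, where they are known.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\section{The Necessity of Genericity}\label{s:conv}

Now $\phi_T$ is arbitrary. Consider the condition
\begin{equation}\label{eq:star}
\cE_B^\nu(\chi)\text{ is supported on }b(\nu)\text{ for every }\nu\in B(T).
\end{equation}
Since $\cE_B^\nu$ is ULA, Nakayama's lemma shows that \eqref{eq:star} holds over a local ring as soon as it holds over the residue field.

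\begin{proposition}\label{prop:conv1}
Suppose that $G$ has rank one and that $\Lambda=k$ is an algebraically closed field. If \eqref{eq:star} holds, then $\phi_T$ is generic.
\end{proposition}

\begin{proof}
Suppose not, so that $\chi\circ n_\alpha=\varepsilon_\alpha|\cdot|^e$ for some $\alpha$ and some $e\in\{0,\pm1\}$.

\emph{Reduction to characteristic zero.} Suppose that $\mathrm{char}\,k=\ell$. Let $O$ be the integral closure of the Witt vectors of $k$ in an algebraic closure of their fraction field. The map $n_\alpha$ has compact kernel and closed image. Moreover, $\varepsilon_\alpha$ is nontrivial only for the sum of two simple coroots in the unitary case, and then $n_\alpha$ is injective. So the $O^\times$-valued character $\varepsilon_\alpha|\cdot|^e$ factors through the image of $n_\alpha$. Since $1+\mathfrak m_O$ is divisible, it extends to a smooth lift of $\chi$. This lift satisfies \eqref{eq:star} and is not generic over the fraction field. We may thus assume that $\mathrm{char}\,k=0$.

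Let $\chi_R$ be the deformation \eqref{eq:deform} to $R=k[[x]]$. It satisfies \eqref{eq:star}. Let $J$, $J'$ and $c=J'J$ be as in the appendix, over $R[1/x]$, and let $r$ be the representation $\mathrm{Lie}(\hat U)\circ\phi_T$.

Fix $\gamma\in W_{E'}$ with $\deg\gamma\ne0$, and put $t=\phi_R(\gamma)\in\hat T(R)$. The image of inertia is finite, so a power of $\phi_T(\gamma)$ is $\Gamma$-invariant. The simple coroots form one $\Gamma$-orbit. They therefore take a common value $z$ on $\phi_T(\gamma)$ in the torsion-free group $k^\times/\{\text{roots of unity}\}$. The representation $r$ is induced from a character, or is the sum of two such representations. On these, $\gamma$ has eigenvalues of class $z$ and $z^2$ respectively.

\emph{Case 1: $z\ne1$.} Then $\chi\ne\chi^s$, and $r$ does not contain the trivial character. It contains exactly one of $|\cdot|^{\pm1}$, with multiplicity one. By the appendix, $J$ and $J'$ are defined over $R$ and nonzero modulo $x$, and by \eqref{eq:mu} the function $c$ has a simple zero. Hence both operators are injective and neither is surjective.

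Let $\lambda$ be the sum of the positive coroots, and let $V$ be the irreducible representation of $\hat G$ with lowest weight $-\lambda$. Modulo $x$, no other weight takes the same value on $t$. So there is a polynomial $f\in R[X]$ such that $f(\gamma)$ acts on $T_V\cE_B^0$ and on $T_V\cE_{B^-}^0$ as an idempotent, with images $\cE_B^\lambda$ and $\cE_{B^-}^\lambda$. By \eqref{eq:star}, both images are isomorphic to $j_{b(\lambda)!}\chi_R$, whose endomorphism ring is $R$. The maps induced between them by $J$ and $J'$ have product $c$, so one of them is an isomorphism. Say it is the one induced by $J$; the other case is symmetric.

Let $C=j_{1!}\mathrm{coker}(J)$ be the cone of $J$. Both idempotents factor through $T_V(J)$. So the endomorphism $f(\gamma)$ of $T_VC$ factors through the boundary map of the triangle and is killed by it. Thus $f(\gamma)^2=0$ on $T_VC$, and the excursion operator
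\[ \mathrm{id}\to T_{V^\vee}T_V\xrightarrow{\ (1,f(\gamma)^2)\ }T_{V^\vee}T_V\to\mathrm{id} \]
vanishes on $C$. On $\cE_{B^-}^0$ this operator is a composite of filtered maps, so it is computed on graded pieces. There it equals $\mathrm{tr}(f(t)^2\mid V)=1$. It follows that $\mathrm{coker}(J)=0$, a contradiction.

\emph{Case 2: $z=1$.} Then $r$ contains the trivial character and neither of $|\cdot|^{\pm1}$. So $c$ has a pole by \eqref{eq:mu}. Hence $J$ or $J'$ has a pole, and $\chi=\chi^s$. The two operators are exchanged by $s$ and the substitution $1+x\mapsto(1+x)^{-1}$, so $J$ has a pole, of order $m\ge1$ say.

Modulo $x$, the functional on the Jacquet module defining $x^mJ$ is nonzero and kills the part coming from the open cell. Identifying $i_{B^-}^G(\chi_R)$ with $i_B^G(\chi_R^s)$ and rescaling, we obtain a map
\[ \sigma:i_B^G(\chi_R)\to i_B^G(\chi_R^s),\qquad \sigma\equiv\mathrm{id}\pmod x. \]
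Both $\chi_R$ and $\chi_R^s$ deform $\chi$, so both satisfy \eqref{eq:star}. Only the zero weight space therefore contributes to $j_1^*T_{\g^\vee}\cE_B^0$, and $T_{\g^\vee}(\sigma)$ induces
\[ \tau:\tt^\vee\otimes i_B^G(\chi_R)\to\tt^\vee\otimes i_B^G(\chi_R^s),\qquad\tau\equiv\mathrm{id}\pmod x. \]

For $V\in\mathrm{Rep}(\hat G)$, consider the natural transformation
\[ \mathrm{id}\to T_{V^\vee\otimes V}\xrightarrow{\ (1,\gamma)\ }T_{V^\vee\otimes V}\to T_{\g^\vee}, \]
whose last map is dual to the action of $\g$. Computing on graded pieces, it sends $v\in i_B^G(\chi_R)$ to $d_V(t)\otimes v$, where $d_V(t)\in\tt^\vee\otimes R$ is the differential at $t$ of the character of $V$. For $\chi_R^s$ we get $d_V(st)=s\,d_V(t)$ instead. By naturality,
\[ \tau(d_V(t)\otimes v)=s\,d_V(t)\otimes\sigma(v). \]
Since $2\rho$ is regular, $t$ has trivial stabilizer in the absolute Weyl group. The quotient of $\hat T$ by that group is thus \'etale at $t$ over $R[1/x]$, so the $d_V(t)$ span $\tt^\vee\otimes R[1/x]$. Hence $\tau=s\otimes\sigma$. Modulo $x$ this says that $s$ acts trivially on $\tt^\vee$, which is false.
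\end{proof}

\begin{theorem}\label{thm:converse}
For any $G$ and $\Lambda$, condition \eqref{eq:star} holds if and only if $\phi_T$ is generic. If $\Lambda$ is a field, genericity is also equivalent to the perversity of $\Eis_B(\cS_{\phi_T})$, and to the formula in Theorem \ref{thm:A}(2).
\end{theorem}

\begin{proof}
Genericity implies the other conditions by \S\ref{s:stalks}. Suppose that $\phi_T$ is not generic. To show that \eqref{eq:star} fails, we may assume that $\Lambda$ is an algebraically closed field.

Choose a minimal gallery from $B$ to $B^-$. It crosses every wall. Let $M$ be the rank one Levi attached to the first wall for which $\phi_T$ is not generic. By Proposition \ref{prop:rankone} and transitivity, crossing the earlier walls does not change $\cE_B^\nu$. We may therefore assume that $M$ is the Levi factor of a parabolic $P=MU$ containing $B$.

By Proposition \ref{prop:conv1}, some $\cE_{B\cap M}^\nu$ has a nonzero stalk away from $b(\nu)\in B(M)$. Twisting $M$-bundles by a split central cocharacter $\mu$ carries this sheaf to $\cE_{B\cap M}^{\nu+\mu}$. Its support is finite, so we may arrange that all Newton points in the support are negative on the roots of $U$. These points of $B(M)$ then have distinct images in $B(G)$, and on each of them $\Eis_Pj_{b!}\simeq j_{b!}$ by Proposition \ref{prop:known}. So \eqref{eq:star} fails for $G$.

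Finally, let $\Lambda=k$ be a field and suppose that \eqref{eq:star} fails for $\nu$. Choose $b\ne b(\nu)$ minimal in the support of $\cE_B^\nu$, so that $j_b^*\cE_B^\nu\simeq j_b^!\cE_B^\nu$. If $\Eis_B(\cS_{\phi_T})$ is perverse, or if it satisfies the stalk formula, then this stalk is concentrated in degree $0$.

The deformation \eqref{eq:deform} is generic over $k((x))$. By Theorem \ref{thm:stalks}, the perfect complex $(j_b^*\cE_B^\nu(\chi_R))^K$ is then torsion, so its fibre at $x=0$ has Euler characteristic zero. That fibre is concentrated in one degree, so it vanishes. This holds for all $K$, which contradicts the choice of $b$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{The Refined Averaging Formula}
Let $\mu$ be a dominant cocharacter with reflex field $E_\mu$, and let $V$ be the associated highest weight module or tilting module. Let $\nu=w(b_T)$ map to $b$, in the notation of \cite[\S10]{Ham}. By \cite[Lemma 10.1]{Ham}, the isotypic part $R\Gamma_c^\flat(G,b,\mu)[\rho_{b,w}][-\langle2\rho,\nu_b\rangle]$ of the cohomology of the local shtuka space is our $j_1^*T_Vj_{b*}\rho_\nu$.

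\begin{corollary}
For any $\Lambda$, any generic $\phi_T$ and any $\mu$, there is a $G(E)\times W_{E_\mu}$-equivariant isomorphism
\[ j_1^*T_Vj_{b(\nu)*}\rho_\nu\simeq i_B^G(\chi)\boxtimes(V(\nu)\circ\phi_T). \]
\end{corollary}

\begin{proof}
We have $j_{b(\nu)*}\rho_\nu=\cE^\nu$. The graded pieces of $T_V\cE^\nu$ are sums of the sheaves $\cE^{\nu-\lambda}\boxtimes(V(\lambda)\circ\phi_T)$. By Theorem \ref{thm:stalks}, only $\lambda=\nu$ contributes to the stalk at $1$.
\end{proof}

This proves \cite[Conjecture 1.18]{Ham}, over the reflex field rather than the splitting field. Summing over $\nu$ gives the refined averaging formula \cite[Theorem 1.16]{Ham} under genericity alone.

\subsection{Eigensheaves for Non-Generic Parameters}

\begin{corollary}
Let $\Lambda=\overline{\Q}_\ell$, and suppose that $\chi_\alpha\ne1$ for all coroots $\alpha$. Then for some Borel $B'\supset T$, the sheaf $\Eis_{B'}(\cS_{\phi_T})$ is a Hecke eigensheaf with eigenvalue $\phi$. Its stalk at $1$ contains $i_{B'}^G(\chi)$ as a summand. It is perverse if and only if $\phi_T$ is generic.
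\end{corollary}

\begin{proof}
Fix $\overline{\Q}_\ell\simeq\mathbb C$, and choose $B'$ so that the real exponent of $\chi$ is dominant. Then $\chi_\alpha\notin\{1,|\cdot|^{-1}\}$ for all positive $\alpha$, so $R\Gamma(W,\uu^-\circ\phi_T)=0$ by \S\ref{ss:generic}. Apply Theorems \ref{thm:linear} and \ref{thm:converse}, and \eqref{eq:chambers} with $\nu=0$.
\end{proof}

\appendix
\section{Intertwining Operators in Families}

Let $G$ have rank one, with $W_G=\{1,s\}$. By the geometric lemma, the Jacquet module of $i_B^G(\chi)$ along $B^-$ has a submodule $\chi$, coming from the open cell, with quotient $\chi^s$. Suppose that $\chi\ne\chi^s$ in every residue field. Then this extension splits uniquely, and the projection onto $\chi$ defines
\[ J:i_B^G(\chi)\to i_{B^-}^G(\chi). \]
This operator commutes with base change and is nonzero at every point. Define $J'$ in the opposite direction in the same way. By Frobenius reciprocity, $J'J$ is a scalar $c$. We use three classical facts.

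\begin{enumerate}
\item[(a)] For complex characters, $J$ is the standard intertwining operator. Under unramified twists it is a rational function of one variable, and for unitary $\chi$ its adjoint is $J'$ \cite[\S IV.1]{Wal}.
\item[(b)] For complex characters, put $r=\mathrm{Lie}(\hat U)\circ\phi_T$. Then, up to a holomorphic factor without zeros,
\begin{equation}\label{eq:mu}
c=\frac{L(0,r)\,L(0,r^\vee)}{L(1,r)\,L(1,r^\vee)}.
\end{equation}
This is the formula for the Plancherel measure of the principal series \cite{KS,Sha}.
\item[(c)] For a character $\chi$ with values in $\overline{\mathbb F}_\ell$, the induction of its generic unramified twist is absolutely irreducible \cite[Theorem 5.1]{Dat}.
\end{enumerate}

The values of a smooth character generate a finitely generated field, so \eqref{eq:mu} applies over any field of characteristic zero. The next argument adapts the specialization argument of \cite[Proposition 7.4]{Ham} to the universal family.

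\begin{proposition}\label{prop:inter}
For any $\Lambda$ and any generic $\phi_T$, we have $i_B^G(\chi)\simeq i_{B^-}^G(\chi)$.
\end{proposition}

\begin{proof}
We may take $\Lambda=A$ as in Lemma \ref{lem:univ}. On $K$-invariants, $J$ and $J'$ are rational maps between finite projective $A$-modules of the same rank.

Consider a generic point of $\mathrm{Spec}(A/\ell)$. The corresponding component of the special fibre is stable under unramified twists, so $\chi\ne\chi^s$ at this point, and $J$ and $J'$ are defined there. By (c), $c$ is not identically zero on that component, so it does not vanish at this point.

Consider next a point of characteristic zero, which we view as a generic complex character $\chi$. By (b), $c$ is finite and nonzero at $\chi$. If $\chi\ne\chi^s$, then $J$ and $J'$ are defined at $\chi$. If $\chi=\chi^s$, twist by a character of $G(E)$ to make $\chi$ unitary. By (a) we have $J^*J=c$ on nearby unitary twists. So $J$ and $J'$ are bounded there and have no pole at $\chi$.

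Thus $J$ and $J'$ are regular in codimension one. Since $A$ is Cohen--Macaulay, they are regular everywhere. The element $c\in A$ lies in no prime of height at most one, so it is a unit by Krull's principal ideal theorem. Hence $J$ is an isomorphism.
\end{proof}

\end{document}
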